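\documentclass[12pt,leqno]{article}
\usepackage{amsfonts,latexsym,amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\e{\varepsilon}
\def\Gr{{\rm Gr}}
\DeclareMathOperator{\vr}{vrad}
\DeclareMathOperator{\tr}{tr}
\newcommand{\ls}{\leqslant}
\newcommand{\gr}{\geqslant}

\begin{document}
\small

\title{\bf Sharp volume comparison for sections and projections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the order of the best constants in the isomorphic Busemann-Petty and Shephard problems for subspaces of every dimension. If all $m$-dimensional central sections, or all $m$-dimensional projections, of one origin-symmetric convex body in $\R^n$ are smaller than those of another, then the ratio of their volume radii is at most of the order $\sqrt{\min\{m,\log(en/m)\}}$, and this order is attained. This answers a question of Giannopoulos and Koldobsky in the negative. For projections of codimension $k\ls n/2$ we obtain the sharp bound $(Cn/k)^{k/2}$ for the ratio of volumes. It follows from a reverse isoperimetric inequality for all quermassintegrals.
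\end{abstract}

\section{Introduction}

A basic task of geometric tomography is to bound the volume of a body when only the volumes of its sections, or of its projections, of a fixed dimension are known. Here we determine the order of the best possible bounds. Throughout, $1\ls m<n$ and $k=n-m$. We write $\Gr_m$ for the set of $m$-dimensional subspaces of $\R^n$ and $\omega_d$ for the volume of the Euclidean unit ball $B_2^d$. A $d$-dimensional set $A$ has volume $|A|$ and volume radius $\vr(A)=(|A|/\omega_d)^{1/d}$. The letters $c,C,C_0,\ldots$ denote positive absolute constants, and $a\simeq b$ means $ca\ls b\ls Ca$.

Sections are treated first. Denote by $B(n,m)$ the least number such that, for all origin-symmetric convex bodies $K,L$ in $\R^n$,
\begin{equation}\label{def-B}
|K\cap F|\ls |L\cap F|\ \hbox{ for all } F\in\Gr_m\quad\Longrightarrow\quad |K|\ls B(n,m)\,|L|.
\end{equation}

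\begin{question}\label{q-sect}
What is the order of $B(n,m)$? In particular, does the hypothesis in \eqref{def-B} imply $\vr(K)\ls C\vr(L)$?
\end{question}

The Busemann-Petty problem asks whether $B(n,n-1)=1$, and this is so exactly when $n\ls4$; see \cite{GKS}. Clearly $B(n,1)=1$. Bourgain and Zhang \cite{BZ} showed that $B(n,m)>1$ for $m\gr4$, and recently Lin, Liu and Xiong \cite{LLX} proved that $B(n,2)=B(n,3)=1$. The slicing theorem of Klartag and Lehec \cite{KL}, combined with \cite[Theorem 1.5]{GK1}, gives
\begin{equation}\label{slicing}
B(n,m)^{\frac mn}\ls C^k .
\end{equation}
This answers Question \ref{q-sect} when $m$ is proportional to $n$. For smaller $m$ it only bounds the ratio of volume radii by $C^{n/m}$.

Our first result gives the answer for all $n$ and $m$. Put
$$\ell_m=\min\{m,\ \log(en/m)\}.$$

\begin{theorem}\label{main-sect}
For all $1\ls m<n$,
\begin{equation}\label{eq-main-sect}
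\big(c\sqrt{\ell_m}\big)^{k}\ls B(n,m)\ls \big(C\sqrt{\ell_m}\big)^{k}.
\end{equation}
In particular, $B(n,m)^{1/n}\simeq\sqrt{\ell_m}$.
\end{theorem}

The last assertion follows from \eqref{eq-main-sect} because $1\ls\ell_m^{m/n}\ls e$. Thus volume radii can be compared with a bounded constant if and only if $\min\{m,n/m\}$ stays bounded. We assemble the upper bound in \eqref{eq-main-sect} from known results, namely the slicing theorem, a recent estimate of Paouris and Pathak \cite{PP}, and the Blaschke-Petkantschin formula as used in \cite{CGL}. The new part is the lower bound. It comes from one body, which works for all $m$ at once.

\begin{theorem}\label{body}
For every $n$ there is an origin-symmetric convex body $K$ in $\R^n$ with $\vr(K)=1$ such that
$$\vr(K\cap F)\ls \frac{C}{\sqrt{\ell_m}}\qquad\hbox{for all } 1\ls m<n \hbox{ and all } F\in\Gr_m .$$
\end{theorem}

A typical section of the cube satisfies a bound of this kind, but the cube also has large sections, spanned by disjointly supported sign vectors. The point of Theorem \ref{body} is that there are no exceptional subspaces.

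For nested bodies $L\subset K$, Giannopoulos and Koldobsky \cite{GK2} asked whether the slicing inequality can be strengthened to the volume difference inequality
$$|K|^{\frac mn}-|L|^{\frac mn}\ls C^k\max_{F\in\Gr_m}\big(|K\cap F|-|L\cap F|\big).$$
Tao \cite{Tao} has shown that it cannot. The body of Theorem \ref{body} shows that inclusion does not help in the comparison of volume radii either.

\begin{corollary}\label{nested}
For all $1\ls m<n$ there are origin-symmetric convex bodies $L\subset K$ in $\R^n$ such that $\vr(K\cap F)\ls C\vr(L\cap F)$ for every $F\in\Gr_m$, while $\vr(K)\gr\sqrt{\ell_m}\,\vr(L)$.
\end{corollary}

The constants in \eqref{eq-main-sect} do not distinguish $m=3$ from $m=4$. The next theorem shows that at this point $B(n,m)$ jumps from $1$ to an exponentially large value.

\begin{theorem}\label{four}
If $4\ls m\ls cn$, then $B(n,m)\gr e^{cn}$.
\end{theorem}

\medskip

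We now turn to projections. Write $K|F$ for the orthogonal projection of $K$ onto $F$. Denote by $S(n,m)$ the least number such that, for all convex bodies $K,L$ in $\R^n$,
\begin{equation}\label{def-S}
\big|K|F\big|\ls \big|L|F\big|\ \hbox{ for all } F\in\Gr_m\quad\Longrightarrow\quad |K|\ls S(n,m)\,|L|.
\end{equation}
The case $m=n-1$ is the isomorphic Shephard problem, for which Ball \cite{Ball-sh} found the order $\sqrt n$. Goodey and Zhang \cite{GZ} proved that $S(n,m)>1$ for $m\gr2$. Giannopoulos and Koldobsky \cite{GK1} showed that
$$S(n,m)^{1/n}\ls C\min\big\{\log n,\ \sqrt{n/m}\,\log(en/m)\big\}$$
and posed the following problem \cite[Question 1.6]{GK1}.

\begin{question}\label{q-proj}
Is $S(n,m)^{1/n}$ bounded by an absolute constant?
\end{question}

The answer is negative, and the order of $S(n,m)$ can be found in every dimension.

\begin{theorem}\label{main-proj}
For all $1\ls m<n$,
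\begin{equation}\label{eq-main-proj}
\Big(c\sqrt{\tfrac nk\,\ell_m}\Big)^{k}\ls S(n,m)\ls \Big(C\sqrt{\tfrac nk\,\ell_m}\Big)^{k}.
\end{equation}
In particular, $S(n,m)^{1/n}\simeq\sqrt{\ell_m}$. The lower bound is attained with $K$ a Euclidean ball and $L$ origin-symmetric.
\end{theorem}

For $m<n/2$ this follows from the results on sections by polarity. For $m\gr n/2$ it extends Ball's theorem to every codimension, and here we need a reverse isoperimetric inequality. The quermassintegrals $W_j(L)$ are defined by Steiner's formula
\begin{equation}\label{steiner}
|L+rB_2^n|=\sum_{j=0}^n\binom nj W_j(L)\,r^j .
\end{equation}

\begin{theorem}\label{reverse}
Every convex body in $\R^n$ has an affine image $L$ of volume $1$ such that
\begin{equation}\label{eq-parallel}
|L+rB_2^n|\ls\exp\big(C(nr)^{2/3}\big)\qquad\hbox{for all } r>0,
\end{equation}
and
\begin{equation}\label{eq-quer}
W_k(L)\ls \big(C/\sqrt k\big)^k\qquad\hbox{for all } 1\ls k\ls n.
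\end{equation}
\end{theorem}

The unit cube has $W_k=\omega_k$, and $\omega_k^{1/k}\simeq1/\sqrt k$. So \eqref{eq-quer} says that $W_k(L)$ is at most $C^k$ times its value for the cube. The case $k=1$ is the isomorphic form of Ball's reverse isoperimetric inequality \cite{Ball-vr}, and the case $k\simeq n$ follows from Milman's reverse Brunn-Minkowski inequality \cite{Milman}. In between, the optimal covering estimates of Paouris and Pathak \cite{PP} give \eqref{eq-quer} with an extra factor $(\log(en/k))^{k/2}$. We remove this factor by estimating the entropy along the heat flow instead of covering numbers.

\medskip

Section \ref{sections} contains the proofs of the results on sections, and Section \ref{projections} those on projections. Known results are stated where they are first needed. Standard facts quoted without a reference can be found in \cite{AGM} and \cite{Schneider}, and facts on the Brenier map in \cite{Villani}.

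\section{Volume comparison for sections}\label{sections}

We write $\|x\|_2$ for the Euclidean norm and $D^\circ$ for the polar body. The polar of $K\cap F$ in $F$ is $K^\circ|F$. For an origin-symmetric convex body $D$ of any dimension, the inequalities of Bourgain-Milman and Santal\'o state that
\begin{equation}\label{santalo}
c\ls\vr(D)\vr(D^\circ)\ls1.
\end{equation}
By Milman's theorem \cite{Milman}, for every origin-symmetric convex body $D$ in $\R^m$ there is a centered ellipsoid ${\cal E}$ with $|{\cal E}|=|D|$ which is covered by $C^m$ translates of $D$. We call it an $M$-ellipsoid of $D$. If $H$ is a subspace and $A\subset{\cal E}\cap H$ is an origin-symmetric convex body in $H$, then each set $A\cap(x+D)$ lies in a translate of $2(A\cap D)$. Hence, with volumes taken in $H$,
\begin{equation}\label{M}
|A\cap D|\gr C_0^{-m}|A|,
\end{equation}
where $C_0\gr1$. We also use the Khatri-\v Sid\'ak lemma \cite{Sidak}: if $\gamma$ is a centered Gaussian measure, $D$ is an origin-symmetric convex set and $P=\{|\langle w,\cdot\rangle|\ls1\}$ is a slab, then $\gamma(D\cap P)\gr\gamma(D)\gamma(P)$.

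The body in Theorem \ref{body} is an intersection of $9n$ random slabs. Random polytopes of this type, and the use of the Khatri-\v Sid\'ak lemma for volume estimates, go back to Gluskin \cite{Gluskin1,Gluskin2}. To control all subspaces we need estimates that fail with probability at most $e^{-Cnm}$, and we get them by adding the slabs one at a time. The first lemma deals with one slab. It rests on the link between random polytopes and $L_p$-centroid bodies found in \cite{DGT}; see \cite{PPiv} for related small ball estimates.

\begin{lemma}\label{cut}
Let $D$ be an origin-symmetric convex body in $\R^m$, let $1\ls p\ls m$, and let $g$ be a standard Gaussian vector in $\R^m$. Then
$${\mathbb P}\Big(\big|D\cap\{|\langle g,\cdot\rangle|\ls1\}\big|>(1-e^{-C_1p})|D|\Big)\ls\Big(\frac{C_2}{\sqrt p\,\vr(D)}\Big)^m,$$
where $C_1,C_2\gr1$.
\end{lemma}

\noindent{\bf Proof.} Let $Y$ be uniformly distributed in $D$, and let $A=\{w:\E|\langle w,Y\rangle|^p\ls2^p\}$. By Borell's lemma, the $L_{2p}$-norm of $\langle w,Y\rangle$ is at most $C$ times its $L_p$-norm. So for $w\notin A$ the Paley-Zygmund inequality gives
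$${\mathbb P}(|\langle w,Y\rangle|>1)\gr\tfrac14C^{-2p}\gr e^{-C_1p}.$$
It remains to bound ${\mathbb P}(g\in A)$. By the theorem of Lutwak and Zhang \cite{LZ}, among bodies $D$ of given volume, $|A|$ is largest when $D$ is a ball. For the ball of radius $v$, the $L_p$-norm of $\langle w,Y\rangle$ is at least $cv\sqrt{p/m}\,\|w\|_2$. Therefore $\vr(A)\ls C\sqrt{m/p}/\vr(D)$, and we conclude with ${\mathbb P}(g\in A)\ls(2\pi)^{-m/2}|A|$. \qed

\medskip

Next we bound, uniformly in $F$, the part of $K\cap F$ that lies in a ball of suitable radius.

\begin{lemma}\label{uniform}
For every $a\gr1$ there are $R,\ell_*\gr1$, depending only on $a$, with the following property. For every $n$ there is an origin-symmetric convex body $K\subset3B_2^n$ with $\vr(K)\gr c$ such that, with $r_m=R/\sqrt{\ell_m}$,
\begin{equation}\label{eq-uniform}
\vr(K\cap F\cap r_mB_2^n)\ls r_m/a\qquad\hbox{whenever } \ell_m\gr\ell_* \hbox{ and } F\in\Gr_m.
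\end{equation}
\end{lemma}

\noindent{\bf Proof.} We will choose $\ell_*\gr10$. If $n<\ell_*$, then \eqref{eq-uniform} is vacuous and we take $K=B_2^n$. Otherwise, let $\Gamma$ be the $9n\times n$ matrix with independent standard Gaussian rows $g_j$, and put
$$K=\{x\in\R^n:\ |\langle g_j,x\rangle|\ls1,\ 1\ls j\ls9n\}.$$
With probability at least $1-2e^{-n/2}$ all singular values of $\Gamma$ lie in $[\sqrt n,5\sqrt n]$; see \cite[Theorem II.13]{DS}. Call this event $\Omega$. On $\Omega$ we have $K\subset3B_2^n$. Moreover, $\Gamma K$ is a central section of $[-1,1]^{9n}$, so it has volume at least $2^n$ by Vaaler's theorem \cite{Vaaler}. Hence $|K|^{1/n}\gr2/(5\sqrt n)$ and $\vr(K)\gr c$ on $\Omega$.

Fix $m$ with $\ell=\ell_m\gr\ell_*$, and write $r=r_m$ and $b=2e^7a$. In the set of isometric embeddings $\R^m\to\R^n$ choose a $\frac1{10R}$-net ${\cal N}$ for the operator norm, with at most $(30R)^{nm}$ elements. For $U_0\in{\cal N}$ and a set $J$ of $8n$ indices let
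$$D(U_0,J)=\{y\in rB_2^m:\ |\langle U_0^*g_j,y\rangle|\ls1\hbox{ for all } j\in J\}.$$

We claim that if $\Omega$ occurs and \eqref{eq-uniform} fails for some $F\in\Gr_m$, then
\begin{equation}\label{net}
\vr(D(U_0,J))\gr r/b\qquad\hbox{for some } U_0 \hbox{ and } J.
\end{equation}
Let $U$ be an isometry onto $F$. The body $D=\{y\in rB_2^m:Uy\in K\}$ has $\vr(D)>r/a$. Choose $U_0\in{\cal N}$ with $\|U-U_0\|\ls\frac1{10R}$ and put $w_j=(U-U_0)^*g_j$. Then
$$\sum_j\|w_j\|_2^2=\|\Gamma(U-U_0)\|_{\rm HS}^2\ls\frac{nm}{4R^2},$$
so there is a set $J$ of $8n$ indices for which $\|w_j\|_2\ls\sqrt m/(2R)$. Let $D'$ be the intersection of $D$ with the slabs $|\langle w_j,\cdot\rangle|\ls1$, $j\in J$. If $\ell=m$, these slabs contain $rB_2^m$ and $D'=D$. If $\ell=\log(en/m)$, let $\gamma$ be the centered Gaussian measure with covariance $(r^2/m)I$. Under $\gamma$ each $\langle w_j,\cdot\rangle$, $j\in J$, has variance at most $1/(4\ell)$. So each slab has measure at least $1-e^{-2\ell}\gr1-\frac m{en}$, and the Khatri-\v Sid\'ak lemma gives
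$$\gamma(D')\gr\Big(1-\frac m{en}\Big)^{8n}\gamma(D)\gr e^{-6m}\gamma(D).$$
On $rB_2^m$ the density of $\gamma$ varies by a factor of at most $e^{m/2}$. Thus $\vr(D')\gr e^{-7}\vr(D)$ in both cases. Since $\frac12D'\subset D(U_0,J)$, we get \eqref{net}.

Now fix $U_0$ and $J$. The vectors $U_0^*g_j$ are independent standard Gaussian vectors in $\R^m$. Start with $D_0=rB_2^m$ and intersect with the $8n$ slabs one after another, to obtain $D_0\supset D_1\supset\cdots\supset D_{8n}=D(U_0,J)$. Call step $i$ {\it idle} if
$$\vr(D_{i-1})\gr r/b\qquad\hbox{and}\qquad|D_i|>(1-e^{-\ell/2})|D_{i-1}|.$$
If $\ell_*\gr2C_1$, then Lemma \ref{cut} applies with $p=\ell/(2C_1)$. It shows that, conditionally on the earlier steps, step $i$ is idle with probability at most $(C_3b/R)^m$, where $C_3=C_2\sqrt{2C_1}$.

Suppose that $\vr(D_{8n})\gr r/b$. Then every step that is not idle decreases $\log|D_i|$ by at least $e^{-\ell/2}$, and the total decrease is at most $m\log b$. Since $m\ls ne^{1-\ell}$, the number of such steps is at most
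$$e^{\ell/2}m\log b\ls ne^{1-\ell/2}\log b\ls n,$$
provided that $\ell_*$ is large enough in terms of $a$. So at least $7n$ steps are idle, an event of probability at most $2^{8n}(C_3b/R)^{7nm}$. Summing over $U_0$ and $J$, we see that \eqref{net} has probability at most
$$(30R)^{nm}\,2^{17n}\,(C_3b/R)^{7nm}\ls e^{-nm},$$
provided that $R$ is large enough in terms of $a$. Finally, $2e^{-n/2}+\sum_{m\gr1}e^{-nm}<1$. \qed

\bigskip

Lemma \ref{uniform} says nothing about the part of a section outside $r_mB_2^n$. We control this part by sections of half the dimension.

\medskip

\noindent{\bf Proof of Theorem \ref{body}.} Take $K$ from Lemma \ref{uniform} with $a=2C_0^2$. Let $\tau$ be the least number such that $\tau\gr R$ and $\vr(K\cap F)\ls\tau/\sqrt{\ell_m}$ for all $m$ and $F\in\Gr_m$. Since $\vr(K)\gr c$, it is enough to show that $\tau\ls C$ and then rescale $K$.

Let $F\in\Gr_m$. If $\ell_m<2\ell_*$, then $\sqrt{\ell_m}\vr(K\cap F)\ls3\sqrt{2\ell_*}$. Suppose that $\ell_m\gr2\ell_*$, and put $j=\lceil m/2\rceil$. Then $\ell_j\gr\ell_m/2\gr\ell_*$ and $\frac12\ls\frac jm\ls\frac23$. Let ${\cal E}$ be an $M$-ellipsoid of $K\cap F$, with semiaxes $\lambda_1\gr\cdots\gr\lambda_m$, and let $H$ be the span of the first $j$ axes.

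If $\lambda_j\gr r_j$, then \eqref{M} with $A=r_jB_2^n\cap H$ gives $\vr(K\cap H\cap r_jB_2^n)\gr r_j/C_0^2$, contrary to \eqref{eq-uniform}. Hence $\lambda_i<R/\sqrt{\ell_j}$ for all $i\gr j$. Also, \eqref{M} with $A={\cal E}\cap H$ gives
$$(\lambda_1\cdots\lambda_j)^{1/j}\ls C_0^2\vr(K\cap H)\ls C_0^2\tau/\sqrt{\ell_j}.$$
Since $\vr(K\cap F)=(\lambda_1\cdots\lambda_m)^{1/m}$, we obtain
$$\sqrt{\ell_m}\,\vr(K\cap F)\ls\sqrt2\,(C_0^2\tau)^{j/m}R^{1-j/m}\ls\sqrt2\,(C_0^2\tau)^{2/3}R^{1/3}.$$
Therefore $\tau\ls\max\{R,\,3\sqrt{2\ell_*},\,\sqrt2(C_0^2\tau)^{2/3}R^{1/3}\}$, which yields $\tau\ls\max\{3\sqrt{2\ell_*},\,2^{3/2}C_0^4R\}$. \qed

\bigskip

\noindent{\bf Proof of Corollary \ref{nested}.} Take $K$ from Theorem \ref{body}, and put $r=1/\sqrt{\ell_m}$ and $L=K\cap rB_2^n$. Then $\vr(L)\ls r$. Given $F\in\Gr_m$, let ${\cal E}$ and $\lambda_1\gr\cdots\gr\lambda_m$ be as in the preceding proof, and suppose that exactly $i$ of the semiaxes exceed $r$. Shortening these to $r$ we get an ellipsoid ${\cal E}'\subset{\cal E}\cap rB_2^n$. By \eqref{M},
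$$|L\cap F|\gr|{\cal E}'\cap K|\gr C_0^{-m}|{\cal E}'|=C_0^{-m}\,\frac{r^i}{\lambda_1\cdots\lambda_i}\,|K\cap F|.$$
If $i=0$ we are done. Otherwise apply \eqref{M} and Theorem \ref{body} in the span of the first $i$ axes. Since $\ell_i\gr\frac im\ell_m$ and $(m/i)^{i}\ls e^m$, this gives
$$\lambda_1\cdots\lambda_i\ls C_0^m\big(C/\sqrt{\ell_i}\big)^i\ls C_0^mC^i(m/i)^{i/2}r^i\ls C_4^mr^i,$$
and the result follows. \qed

\bigskip

For the upper bound in Theorem \ref{main-sect} we use the normalized dual affine quermassintegrals
$$\Phi_m(K)=\Big(\int_{\Gr_m}\vr(K\cap F)^{mn}\,d\nu(F)\Big)^{\frac1{mn}},$$
where $\nu$ is the Haar probability measure. Grinberg \cite{Grinberg} proved that $\Phi_m(K)/\vr(K)$ is invariant under $GL(n)$ and is at most $1$. We need three more known results.

First, if $K$ is an origin-symmetric convex body of volume $1$ with isotropic constant $L_K$, then $\omega_m\Phi_m(K)^m\gr(c/L_K)^k$; see \cite{DP} or \cite[Lemma 3.1]{GK1}. As $L_K\ls C$ by \cite{KL}, and $\omega_m\ls e^{k/2}\omega_n^{m/n}$, every origin-symmetric convex body satisfies
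\begin{equation}\label{known1}
\Phi_m(K)\gr C^{-k/m}\vr(K).
\end{equation}
Second, by \cite[Theorem 1.3]{PP}, every convex body in $\R^n$ has a linear image $D$ such that
\begin{equation}\label{known2}
\Big(\int_{\Gr_m}\vr(D|F)^m\,d\nu(F)\Big)^{1/m}\ls C\sqrt{\log(en/m)}\,\vr(D).
\end{equation}
Third, the Blaschke-Petkantschin formula states that, with a constant $p(n,m)$ independent of $K$,
\begin{equation}\label{known3}
|K|^m=p(n,m)\int_{\Gr_m}\int_{(K\cap F)^m}|{\rm conv}(0,x_1,\ldots,x_m)|^k\,dx_1\cdots dx_m\,d\nu(F).
\end{equation}

\medskip

\noindent{\bf Proof of Theorem \ref{main-sect}.} Comparing the body of Theorem \ref{body} with the ball of radius $C/\sqrt{\ell_m}$, we get $B(n,m)\gr(\sqrt{\ell_m}/C)^n$. Since $B(n,m)\gr1$, we have $B(n,m)\gr B(n,m)^{k/n}$, and the lower bound follows.

The hypothesis in \eqref{def-B} gives $\Phi_m(K)\ls\Phi_m(L)\ls\vr(L)$. So the upper bound follows from
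\begin{equation}\label{phi}
\Phi_m(K)\gr\big(C\sqrt{\ell_m}\big)^{-k/n}\vr(K).
\end{equation}
For $m\gr n/2$ this is a consequence of \eqref{known1}. Let $m<n/2$, so that $k\gr2$.

Suppose that $\ell_m=m$. The simplex in \eqref{known3} lies in $K\cap F$, so $|K|^m\ls p(n,m)\,\omega_m^n\Phi_m(K)^{mn}$. For independent uniform points of $B_2^m$, the second moment of the volume of this simplex equals $1/(m!\,(m+2)^m)$, which is at least $\omega_m^2(c/\sqrt m)^{2m}$. Hence \eqref{known3} for the ball, together with H\"older's inequality, gives $\omega_n^m\gr p(n,m)\,\omega_m^n(c/\sqrt m)^{mk}$. Dividing the two estimates we get \eqref{phi}.

Suppose that $\ell_m=\log(en/m)$. By linear invariance we may assume that $D=K^\circ$ satisfies \eqref{known2}. By H\"older's inequality, \eqref{santalo} and Jensen's inequality,
$$\Phi_m(K)\gr c\Big(\int_{\Gr_m}\vr(D|F)^{-m}\,d\nu(F)\Big)^{1/m}\gr\frac{c'}{\sqrt{\ell_m}\,\vr(D)}\gr\frac{c'\vr(K)}{\sqrt{\ell_m}}.$$
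This implies \eqref{phi}, because $k/n>1/2$ and $\ell_m^{m/n}\ls e$. \qed

\begin{remark}\rm The same proof gives a volume difference inequality that needs no inclusion between the bodies. Suppose that $\e\gr0$ and $|K\cap F|\ls|L\cap F|+\e$ for all $F\in\Gr_m$. Then \eqref{phi} and the triangle inequality in $L_n(\nu)$ give
$$\big(C\sqrt{\ell_m}\big)^{-\frac{km}n}|K|^{\frac mn}-|L|^{\frac mn}\ls\frac{\omega_n^{m/n}}{\omega_m}\,\e.$$
By Theorem \ref{main-sect}, the factor on the left is optimal up to the value of $C$, already for $\e=0$.
\end{remark}

Theorem \ref{four} is proved by perturbing the $m$-th power of a radial function, as in the classical counterexamples to the Busemann-Petty problem. We use a perturbation whose second derivatives are bounded independently of $n$. It comes from the fact that the uniform distribution on an interval is not a marginal of a rotation invariant measure on $\R^4$.

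\medskip

\noindent{\bf Proof of Theorem \ref{four}.} Theorem \ref{body} gives $B(n,m)\gr2^n$ once $\ell_m$ exceeds an absolute constant. So it suffices to prove, for each fixed $m\gr4$, that $B(n,m)\gr e^{c_mn}$ for some $c_m>0$ and all large $n$.

Let $\psi_0,\psi_1,\psi_2$ be smooth probability densities supported in $(0,0.1)$, $(0.9,1)$ and $(1,1.1)$, respectively. Let $\psi$ be the even function equal to $\psi_1-0.9\psi_0-2\psi_2$ on $[0,\infty)$. Then $\int_0^1\psi=0.1$. For $r>0$ put $w_r(t)=(1-t^2/r^2)_+^{1/2}$. We have
\begin{equation}\label{psi}
\int_0^\infty\psi(t)w_r(t)\,dt\ls w_r(0.9)-0.9\,w_r(0.1)-2w_r(1.1)\ls0.
\end{equation}
Indeed, $w_r(0.9)=0$ for $r\ls0.9$. For $0.9\ls r\ls1.5$ we have $w_r(0.9)\ls0.8\ls0.9\,w_r(0.1)$, and for $r\gr1.5$ we have $2w_r(1.1)\gr1$. For $x\in\R^n\setminus\{0\}$ put
$$\|x\|_*=\sqrt{3/n}\,\|x\|_2,\qquad\Psi(x)=\frac1n\sum_{i=1}^n\psi\Big(\frac{x_i}{\|x\|_*}\Big).$$
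On the unit sphere of a four-dimensional subspace, $x_i/\|x\|_*$ is a linear functional. It either vanishes or has a density proportional to some $w_r$. By \eqref{psi} and $\psi(0)=0$, the integral of $\Psi$ over this sphere is non-positive. Averaging over the four-dimensional subspaces of $F$, we get
\begin{equation}\label{radon}
\int_{S^{n-1}\cap F}\Psi(\theta)\,d\theta\ls0\qquad\hbox{for all } F\in\Gr_m.
\end{equation}

Let $0<\delta\ls1/2$ and $n\gr1/\delta$. Let ${\cal A}$ be the set of $a\in[\delta,1/\delta]^n$ with $\sum a_i=n$, and define $L$ by
$$\|x\|_L=\max_{a\in{\cal A}}N_a(x),\qquad N_a(x)=\Big(\frac1n\sum_{i=1}^na_ix_i^2\Big)^{1/2}.$$
Then $[-1,1]^n\subset L$ and $\|x\|_L\gr\|x\|_*/\sqrt3$. We claim that, for a suitable absolute $\delta$ and large $n$,
\begin{equation}\label{half}
|\{x\in L:\Psi(x)>1/20\}|\gr|L|/2.
\end{equation}
Let $x\in L$, $s=\lceil\delta n\rceil$ and $\kappa=1/(1-\delta)$. Take $a_i=\delta+(1-\delta)n/s$ for the $s$ largest of the numbers $x_i^2$, and $a_i=\delta$ for the others. This shows that the $s$ largest numbers have average at most $\kappa$. Hence $\sum_i(x_i^2-\kappa)_+\ls\kappa s\ls4\delta n$. Let $\xi$ be a random vector whose coordinates are independent with probability density $Z_\delta^{-1}\exp(-(t^2-\kappa)_+/\sqrt\delta)$. Then
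$$|\{x\in L:\Psi(x)\ls1/20\}|\ls\big(Z_\delta e^{4\sqrt\delta}\big)^n\,{\mathbb P}(\Psi(\xi)\ls1/20).$$
As $\delta\to0$ we have $Z_\delta\to2$, $\E\xi_1^2\to1/3$ and $\E\psi(\xi_1)\to0.1$, and $\xi_1$ is subgaussian uniformly in $\delta$. Also $|\psi(t/\lambda)-\psi(t)|\ls C|\log\lambda|$ for $\lambda>0$. Bernstein's inequality for $\sum\xi_i^2$ and for $\sum\psi(\xi_i)$ now shows that the last probability is at most $4e^{-c_1n}$, with the same $c_1>0$ for all small $\delta$. Fix such a $\delta$ with $Z_\delta e^{4\sqrt\delta}\ls2e^{c_1/2}$. Since $|L|\gr2^n$, we obtain \eqref{half}.

For $\e>0$ define $K$ by
$$\|x\|_K^{-m}=\|x\|_L^{-m}+\e\,\Psi(x)\|x\|_*^{-m}.$$
We check that $K$ is a convex body for some $\e$ depending only on $m$. For small $\e$,
$$\|x\|_K^2=\max_{a\in{\cal A}}\Theta_a(x),\qquad\Theta_a=N_a^2\,\big(1+\e\,\Psi\, N_a^m\|\cdot\|_*^{-m}\big)^{-2/m}.$$
Let $\|x\|_*=\|h\|_*=1$ and $y(t)=(x+th)/\|x+th\|_*$. At $t=0$, the norms $\|y'\|_*$ and $\|y''\|_*$ are bounded by an absolute constant. So the same is true of
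$$\partial_h\Psi(x)=\frac1n\sum_i\psi'(y_i)y_i'\qquad\hbox{and}\qquad\partial_h^2\Psi(x)=\frac1n\sum_i\big(\psi''(y_i)(y_i')^2+\psi'(y_i)y_i''\big).$$
The quadratic form $N_a^2$ lies between $\frac\delta3\|\cdot\|_*^2$ and $\frac1{3\delta}\|\cdot\|_*^2$. Hence $\partial_h^2\Theta_a(x)\gr2\delta/3-C(m,\delta)\e$, with $C(m,\delta)$ independent of $n$ and $a$. For a small $\e=\e(m)$ all the functions $\Theta_a$ are therefore convex, and so is $K$.

By \eqref{radon} and integration in polar coordinates, $|K\cap F|\ls|L\cap F|$ for all $F\in\Gr_m$. On the cone $\{\Psi>1/20\}$ we have $(\|x\|_L/\|x\|_K)^m\gr1+\e\,3^{-m/2}/20$. So \eqref{half} gives
$$|K|\gr\tfrac12\big(1+\e\,3^{-m/2}/20\big)^{n/m}|L|,$$
as required. \qed

\section{Volume comparison for projections}\label{projections}

We denote by $h_L$ the support function of $L$ and by $\gamma_n$ the standard Gaussian measure. The letters $G,G'$ stand for independent standard Gaussian vectors in $\R^n$. We use two standard Gaussian facts. If $u,v:\R^n\to\R^n$ are Lipschitz and $G_\rho=\rho G+\sqrt{1-\rho^2}\,G'$, then for $0\ls t\ls1$
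\begin{equation}\label{interp}
\E\langle u(G),v(G_t)\rangle=\langle\E u(G),\E v(G)\rangle+\int_0^t\E\tr\big(\nabla u(G)^*\,\nabla v(G_\rho)\big)\,d\rho,
\end{equation}
as one sees by expanding in Hermite polynomials. If $\phi:\R^n\to\R$ is $\lambda$-Lipschitz and $\gamma_n(A)>0$, then
\begin{equation}\label{conc}
\E\big(\phi(G)\mid G\in A\big)\gr\E\phi(G)-\lambda\sqrt{2\log(1/\gamma_n(A))}.
\end{equation}
This follows from Jensen's inequality and the bound $\E e^{s(\E\phi-\phi)}\ls e^{s^2\lambda^2/2}$.

Theorem \ref{reverse} will be proved in the position of maximal Gaussian measure. This position is due to Bobkov \cite{Bobkov}, and was extended to non-symmetric bodies in \cite{PP}. The first half of the next proof recalls its known properties. Brenier maps from the Gaussian measure have recently been applied to the slicing problem as well; see \cite{KM}.

\begin{lemma}\label{position}
Every convex body in $\R^n$ has an affine image $L$ of volume $1$ for which there is a Lipschitz map $T:\R^n\to L$ such that $J=\nabla T$ is symmetric, $0\ls J\ls I$ almost everywhere, and
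$$\E\,T(G)=0,\qquad\E J(G)\gr\alpha I.$$
Here $\alpha\in(0,1]$ is an absolute constant.
\end{lemma}

\noindent{\bf Proof.} Among the affine images of volume $1$ choose $L$ with the largest Gaussian measure. The maximum exists, because along a divergent sequence of such images the measure tends to zero. Let $Z$ have the law $\gamma_n$ conditioned on $L$. The derivative of $\gamma_n(e^{tA}L+tb)$ at $t=0$ vanishes for every traceless matrix $A$ and every $b\in\R^n$. This means that $\E Z=0$ and ${\rm Cov}(Z)=\beta I$ for some $\beta>0$.

Since $\int_{2L}|L\cap(z-L)|\,dz=1$, some translate of $L$ contains an origin-symmetric convex body $D$ with $2^{-n}\ls|D|\ls1$. A volume preserving linear map takes an $M$-ellipsoid of $D$ to a ball of radius at most $\sqrt n$. By \eqref{M}, the image of $D$ has Gaussian measure at least $c^n$. Hence $\gamma_n(L)\gr c^n$, and the density of $Z$ is at most $C^n$. The entropy of $Z$ thus lies between $-n\log C$ and $\frac n2\log(2\pi e\beta)$, so $\beta\gr\alpha$ for an absolute constant $\alpha\in(0,1]$.

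Let $T$ be the Brenier map from $\gamma_n$ to the law of $Z$. This law has a log-concave density with respect to $\gamma_n$, so Caffarelli's contraction theorem \cite{Caffarelli} gives $0\ls J\ls I$. For $h\in\R^n$, the Gaussian Poincar\'e inequality gives
$$\alpha\|h\|_2^2\ls{\rm Var}\langle T(G),h\rangle\ls\E\|J(G)h\|_2^2\ls\E\langle J(G)h,h\rangle,$$
which completes the proof. \qed

\medskip

Fix $L$ as in Lemma \ref{position}. Let $X$ be uniformly distributed in $L$ and independent of $G,G'$. For $\sigma>0$ the vector $Y=X+\sigma G$ has the smooth log-concave density
$$e^{-V(y)}=\gamma_n\big((y-L)/\sigma\big).$$
Given $Y=y$, the law of $G$ is $\gamma_n$ conditioned on $(y-L)/\sigma$. Differentiating twice, we see that
$$M(y):=\sigma^2\nabla^2V(y)=I-{\rm Cov}(G\mid Y=y),$$
so $0\ls M\ls I$. The entropy and the Fisher information of $Y$ are
$${\cal H}(\sigma)=\E V(Y),\qquad{\cal I}(\sigma)=\E\|\nabla V(Y)\|_2^2=\sigma^{-2}\,\E\tr M(Y),$$
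and de Bruijn's identity reads ${\cal H}'(\sigma)=\sigma{\cal I}(\sigma)$. Let $\varphi_\sigma$ be the density of $\sigma G$ and let $n_L$ be the outer unit normal of $L$. By the divergence theorem,
$$e^{-V(y)}\nabla V(y)=\int_{\partial L}n_L(x)\,\varphi_\sigma(y-x)\,dx.$$
Apply the sublinear function $h_L$ and integrate in $y$. This gives
\begin{equation}\label{support}
\E\,h_L(\nabla V(Y))\ls\int_{\partial L}h_L(n_L(x))\,dx=n|L|=n.
\end{equation}

The following lemma is the main step. We test \eqref{support} on a random point of $L$ that is only weakly correlated with $G$. The resulting error is at most half of the entropy, and it can be absorbed.

\begin{lemma}\label{entropy}
For every $\sigma>0$ we have ${\cal H}(\sigma)\ls Cn\sigma$ and ${\cal I}(\sigma)\ls Cn/\sigma$.
\end{lemma}

\noindent{\bf Proof.} For $0<\rho\ls\alpha/4$ put $J_\rho(g)=\E J(\rho g+\sqrt{1-\rho^2}\,G')$. Then $\rho J_\rho$ is the derivative of the smooth map $g\mapsto\E\,T(\rho g+\sqrt{1-\rho^2}\,G')$. Symmetry of second derivatives and Gaussian integration by parts give, for $h\in\R^n$,
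$$\partial_hJ_\rho(g)=\nabla(J_\rho h)(g)=\frac\rho{\sqrt{1-\rho^2}}\,\E\Big[\big(J(\rho g+\sqrt{1-\rho^2}\,G')h\big)\otimes G'\Big].$$
The coordinates of $G'$ are orthonormal in $L_2$ and $\|Jh\|_2\ls\|h\|_2$. By Bessel's inequality, the last expectation has Hilbert-Schmidt norm at most $\|h\|_2$. Thus $J_\rho$ is $\frac\alpha2$-Lipschitz for the Hilbert-Schmidt norm.

Fix $y$. Since $\|M(y)\|_{\rm HS}^2\ls\tr M(y)$, the function $g\mapsto\tr(M(y)J_\rho(g))$ has Lipschitz constant at most $\frac\alpha2\sqrt{\tr M(y)}$. Its Gaussian mean is at least $\alpha\tr M(y)$. So \eqref{conc} with $A=(y-L)/\sigma$ gives
$$\E\big(\tr(M(Y)J_\rho(G))\mid Y=y\big)\gr\alpha\tr M(y)-\frac\alpha2\sqrt{2V(y)\tr M(y)}\gr\frac\alpha2\Big(\tr M(y)-\frac{V(y)}2\Big).$$
Taking expectations, we get
\begin{equation}\label{trace}
\E\tr\big(M(Y)J(G_\rho)\big)\gr\frac\alpha2\Big(\sigma^2{\cal I}(\sigma)-\frac12{\cal H}(\sigma)\Big).
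\end{equation}
Now apply \eqref{interp}, for fixed $X$, with $u(g)=\nabla V(X+\sigma g)$, $v=T$ and $t=\alpha/4$. Since $T$ takes values in $L$ and has mean zero, \eqref{support} yields
$$n\gr\E\langle\nabla V(Y),T(G_{\alpha/4})\rangle=\frac1\sigma\int_0^{\alpha/4}\E\tr\big(M(Y)J(G_\rho)\big)\,d\rho.$$
Together with \eqref{trace} and de Bruijn's identity this shows that
\begin{equation}\label{ode}
\sigma{\cal H}'(\sigma)-\tfrac12{\cal H}(\sigma)=\sigma^2{\cal I}(\sigma)-\tfrac12{\cal H}(\sigma)\ls8\alpha^{-2}n\sigma.
\end{equation}
Equivalently, $({\cal H}(\sigma)/\sqrt\sigma)'\ls8\alpha^{-2}n/\sqrt\sigma$.

To integrate this from $0$ we need a rough bound for small $\sigma$. Let $d(y)$ be the distance from $y$ to $L$. For $0<s\ls1$, Gibbs' inequality gives
$${\cal H}(\sigma)\ls\frac{\E\,d(Y)^2}{s^2}+\log\int_{\R^n}e^{-d(y)^2/s^2}dy\ls\frac{n\sigma^2}{s^2}+C(L)s,$$
with $C(L)$ independent of $s$ and $\sigma$. Taking $s=\sigma^{2/3}$, we see that ${\cal H}(\sigma)/\sqrt\sigma\to0$ as $\sigma\to0$. Hence ${\cal H}(\sigma)\ls16\alpha^{-2}n\sigma$, and then \eqref{ode} gives $\sigma^2{\cal I}(\sigma)\ls16\alpha^{-2}n\sigma$. \qed

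\bigskip

\noindent{\bf Proof of Theorem \ref{reverse}.} Let $D=L+rB_2^n$, and let $\nabla f$ be the Brenier map from the law of $Y$ to the uniform probability measure on $D$. The Aleksandrov Hessian of $f$ satisfies $\det\nabla^2f=|D|e^{-V}$ almost everywhere, and its trace is at most the distributional Laplacian of $f$. Using $\log t\ls t-1$ and integrating by parts, we get
$$\log|D|-{\cal H}(\sigma)=\E\log\det\nabla^2f(Y)\ls\E\tr\nabla^2f(Y)-n\ls\E\langle\nabla f(Y),\nabla V(Y)\rangle-n.$$
Since $\nabla f$ takes values in $D$ and $h_D=h_L+r\|\cdot\|_2$, inequality \eqref{support} bounds the right-hand side by $r\sqrt{{\cal I}(\sigma)}$. By Lemma \ref{entropy},
$$\log|L+rB_2^n|\ls Cn\sigma+r\sqrt{Cn/\sigma}.$$
The choice $\sigma=(r^2/n)^{1/3}$ gives \eqref{eq-parallel}. Finally, take $r=k^{3/2}/n$ and keep one term of \eqref{steiner}. Since $\binom nk\gr(n/k)^k$, we obtain
$$k^{k/2}\,W_k(L)\ls\binom nkW_k(L)\,r^k\ls e^{Ck},$$
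which is \eqref{eq-quer}. \qed

\bigskip

To pass from quermassintegrals to projections we use Kubota's formula and Aleksandrov's inequality. For every convex body $K$ in $\R^n$,
\begin{equation}\label{kubota}
\frac{\omega_n}{\omega_m}\int_{\Gr_m}\big|K|F\big|\,d\nu(F)=W_k(K)\gr\omega_n^{\frac kn}|K|^{\frac mn}.
\end{equation}

\medskip

\noindent{\bf Proof of Theorem \ref{main-proj}.} Suppose first that $m\gr n/2$, so that $1\ls\ell_m\ls2$. The hypothesis in \eqref{def-S} is preserved when the same invertible affine map is applied to $K$ and $L$. So we may assume that $L$ is as in Theorem \ref{reverse}. By \eqref{kubota},
$$|K|^{\frac mn}\ls\omega_n^{-\frac kn}W_k(K)\ls\omega_n^{-\frac kn}W_k(L)\ls\big(C\sqrt{n/k}\big)^k.$$
Raise this to the power $n/m=1+k/m$. Since $k/m\ls1$ and $(n/k)^{k/m}\ls(n/k)^{2k/n}\ls e$, we get the upper bound in \eqref{eq-main-proj}.

For the lower bound we use Ball's theorem \cite{Ball-sh}: there is an origin-symmetric convex body $L$ of volume $1$ with $\big|L|\xi^\perp\big|\gr c\sqrt n$ for all $\xi\in S^{n-1}$. The function $t\mapsto|L\cap(L+t\xi)|$ is log-concave, equals $1$ at $t=0$, and has right derivative $-\big|L|\xi^\perp\big|$ there. Hence $|L\cap(L+y)|\ls e^{-c\sqrt n\|y\|_2}$ for all $y$. For $F\in\Gr_m$, the Cauchy-Schwarz inequality and Fubini's theorem give
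$$\frac1{\big|L|F\big|}\ls\int_F|L\cap(x+F^\perp)|^2dx=\int_{F^\perp}|L\cap(L+y)|\,dy\ls\frac{k!\,\omega_k}{(c\sqrt n)^k}\ls\big(C\sqrt{k/n}\big)^k.$$
Let $K$ be the ball whose $m$-dimensional projections have volume $(C\sqrt{k/n})^{-k}$. The pair $K,L$ satisfies the hypothesis in \eqref{def-S}. As $S(n,m)\gr1$ and $\omega_n^{m/n}\gr e^{-k/2}\omega_m$, we get
$$S(n,m)\gr S(n,m)^{\frac mn}\gr|K|^{\frac mn}\gr\big(c'\sqrt{n/k}\big)^k.$$

Now suppose that $m<n/2$, so that $k<n<2k$. Let $L$ be the polar of the body in Theorem \ref{body}. By \eqref{santalo}, $\vr(L)\ls1$ and $\vr(L|F)\gr c\sqrt{\ell_m}$ for all $F\in\Gr_m$. Comparison with the ball $K=c\sqrt{\ell_m}\,B_2^n$ gives $S(n,m)\gr S(n,m)^{k/n}\gr(c\sqrt{\ell_m})^k$.

For the upper bound, let $K,L$ satisfy the hypothesis in \eqref{def-S}. As in the proof of Lemma \ref{position}, a translate of $K$ contains an origin-symmetric convex body $K_0$ with $|K_0|\gr2^{-n}|K|$. By the Rogers-Shephard inequality, $L_0=L-L$ has $|L_0|\ls4^n|L|$. For every $F\in\Gr_m$, \eqref{santalo} gives
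$$\vr(L_0^\circ\cap F)\ls\frac1{\vr(L_0|F)}\ls\frac1{\vr(K_0|F)}\ls C\vr(K_0^\circ\cap F).$$
Hence $|L_0^\circ|\ls C^nB(n,m)|K_0^\circ|$. Using \eqref{santalo} once more, we get $|K|\ls C_5^nB(n,m)|L|$. Since $n<2k$, Theorem \ref{main-sect} completes the proof of \eqref{eq-main-proj}.

The relation $S(n,m)^{1/n}\simeq\sqrt{\ell_m}$ follows, because both $(n/k)^{k/n}$ and $\ell_m^{m/n}$ lie in $[1,e]$. \qed

\bigskip

\footnotesize
\bigskip

\noindent{\bf Keywords:} Isomorphic Busemann-Petty problem; Isomorphic Shephard problem; Random polytopes; Quermassintegrals; Reverse isoperimetric inequality.

\smallskip

\noindent{\bf 2020 MSC:} Primary 52A23; Secondary 52A20, 52A39, 52A40, 46B06.

\end{document}
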